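# Thin pro-$p$ groups: rigidity of the Nottingham group and a continuum of twisted loop groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge7$. Nottingham algebras were introduced in the study of thin pro-$p$ groups. They have recently been classified, and there are uncountably many. We show that exactly four of those over $\mathbb F_p$ come from groups. We prove that, apart from finitely many virtually abelian groups, the Nottingham group is the only infinite thin pro-$p$ group whose second diamond has degree greater than $5$. In particular, it is determined by its graded Lie algebra. For each remaining position of the second diamond, $3$ and $5$, we construct $2^{\aleph_0}$ pairwise non-commensurable thin groups with the same Lie algebra.

## 1. Introduction

Throughout, $p\ge7$ is prime and $\mathbb F=\mathbb F_p$. For a pro-$p$ group $G$, let $(G_i)$ be the lower central series and $L(G)=\bigoplus G_i/G_{i+1}$. An element $g\in G_i\setminus G_{i+1}$ has *weight* $i$, and $\bar g$ is its image in $L(G)$.

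An infinite-dimensional graded Lie algebra $L=\bigoplus_{i\ge1}L_i$ is *thin* if $\dim L_1=2$, some other component is two-dimensional, and the *covering property* holds: $[u,L_1]=L_{i+1}$ for $0\ne u\in L_i$. The two-dimensional components are called *diamonds*. A pro-$p$ group $G$ is *thin* if $L(G)$ is a thin Lie algebra over $\mathbb F$. In particular, thin groups are infinite in this paper.

The *Nottingham group* $\mathcal N$ consists of the automorphisms $t\mapsto t+O(t^2)$ of $\mathbb F((t))$. Let $\mathcal N_n$ consist of those with $t\mapsto t+O(t^{n+1})$. Elements of $\mathcal N_n\setminus\mathcal N_{n+1}$ have *depth* $n$.

### Previous results

The second diamond of a thin Lie algebra has degree $3$, $5$, $q$ or $2q-1$, with $q$ a power of $p$ [CMNS, AJ]. For a group this degree is at most $p$, because $G$ has maximal class whenever $G/G_{p+1}$ does [Bl]. So it is $3$, $5$ or $p$. The values $3$ and $5$ occur for linear groups over local fields [CMNS, Ma, KLP], and the value $p$ occurs for $\mathcal N$ [Car].

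Thin Lie algebras with second diamond in degree $q$ are called *Nottingham algebras*. Avitabile and Mattarei [AM1] showed that they are described by the degrees and types of their diamonds. Their classification, which builds on [Car, CM, Av, Yo, AM1, AM2] among other papers, was completed by Avitabile, Caranti and Mattarei [ACM]. There are uncountably many with $q=p$.

To my knowledge, it was not known which of these algebras come from groups, or whether $L(\mathcal N)$ determines $\mathcal N$. Such rigidity can fail: Ershov [Er] constructed a countable family of non-linear groups with Lie algebra $\mathfrak{sl}_2\otimes t\mathbb F[t]$ for a suitable filtration.

### New results

**Theorem A.** *Let $G$ be a thin pro-$p$ group whose second diamond has degree greater than $5$. Then either $G\cong\mathcal N$, or $G$ is one of finitely many virtually abelian groups, all of dimension $p(p-1)$. In particular, a pro-$p$ group with $L(G)\cong L(\mathcal N)$ is isomorphic to $\mathcal N$.*

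**Theorem B.** *Exactly four Nottingham algebras over $\mathbb F$ have the form $L(G)$. They are $L(\mathcal N)$ and the three soluble algebras $\mathcal Y_0,\mathcal Y_1,\mathcal Y_\infty$ of §2.1.*

**Theorem C.** *Let $P$ be one of the following groups:*

1. *a Sylow pro-$p$ subgroup of $\mathrm{SL}_2(\mathbb F[[t]])$;*
2. *a maximal pro-$p$ subgroup of $\mathrm{SU}_3$ for the extension $\mathbb F((\sqrt t))/\mathbb F((t))$;*
3. *the first congruence subgroup of $\mathrm{SL}_n(\mathbb F[[t]])$, where $n\ge2$ and $p\nmid n$.*

*There are $2^{\aleph_0}$ pairwise non-commensurable, hereditarily just infinite pro-$p$ groups $G$ with $L(G)\cong L(P)$. In cases 1 and 2 they are thin, with second diamond in degree $3$ and $5$ respectively.*

The main tool is Theorem 4.1. It attaches to a group with a periodic Lie algebra a complete Lie algebra $\mathfrak g$ on which the group acts. For thin groups we show that $\mathfrak g$ is finite-dimensional over a local field, and we then identify the group through its semilinear action on $\mathfrak g$.

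## 2. Reduction to loop algebras

In §§2, 3, 5 and 6, $G$ is as in Theorem A and $L=L(G)$.

Let $C\neq1$ be a closed normal subgroup, and let $i$ be maximal with $C\le G_i$. The covering property gives
$$[C,G]=G_{i+1}<C. \tag{2.1}$$
So $C$ is open. Since $|G_i:G_{i+1}|\le p^2$, we also have:

* **(T1)** A central section of $G$ of order greater than $p$ is a diamond $G_i/G_{i+1}$.
* **(T2)** If $C,C'$ are open normal subgroups and $C\not\le C'$, then $|C':C\cap C'|\le p$.

### 2.1. Diamond patterns

Brackets are left-normed, and $[ab^i]=[a,b,\dots,b]$. Let $x,y\in L_1$ be the standard generators of [AM1], so $[L_2,y]=0$. If $w$ spans $L_{m-1}$, the diamond $L_m$ has *type* $\mu$ when
$$[wxx]=[wyy]=0,\qquad \mu[wyx]=(1-\mu)[wxy].$$
For $\mu=\infty$ the last relation reads $[wyx]=-[wxy]$. Types $0$ and $1$ denote one-dimensional *fake* diamonds, with $[wx]=0$ and $[wy]=0$ respectively. The second diamond $L_p$ has type $-1$.

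By [AM1], every diamond after the first has a type, and $y$ centralizes each component that neither is nor immediately precedes a (possibly fake) diamond. The degrees and types of the diamonds determine $L$. Two-dimensional components are at least $p-1$ apart.

We name three algebras of Young [Yo]. In $\mathcal Y_\infty$ all diamonds after the second have type $\infty$. In $\mathcal Y_1$ and $\mathcal Y_0$ the components of degree $j>p$ are one-dimensional. Such a component is centralized by $x$ if $j\equiv-1$, respectively $j\equiv-2\pmod p$, and by $y$ otherwise.

We use the classification in the following form.

**Proposition 2.1** ([AM2, Yo, ACM]). *One of the following holds.*

* **(I)** *For some $\delta\in\mathbb F$ and all $k\ge1$, the component $L_{k(p-1)+1}$ is a diamond of type $-1-(k-1)\delta$.*
* **(II)** *$L_{k(p-1)+1}$ is a diamond of type $\infty$ for $2\le k\le p$.*
* **(III)** *$L$ agrees with $\mathcal Y_1$ or $\mathcal Y_0$ in degrees at most $p^2+1$.*

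Indeed, if $L_{2p-1}$ has finite type other than $0,1$, then (I) holds by [AM2, Theorem 3]. If it has type $\infty$, then (II) holds by [AM2, Theorem 2]. If it is fake, Young's classification applies (see [ACM, §5]). In that case $L$ is as in (I), or is $\mathcal Y_0$, $\mathcal Y_1$, a deflation $N(p,r)$, or an algebra $\mathcal T_{p,1}(M)$. The last two follow the pattern of $\mathcal Y_1$ until their third two-dimensional component, which has degree at least $p^2+p-1$.

### 2.2. Powers

For $g\in G_i$ and $b\in G_j$, the Hall–Petrescu formula [LM, §1.1] gives
$$[b,g^p]\equiv[b,\underbrace{g,\dots,g}_{p}]\pmod{G_{i+j}^{\,p}\,G_{pi+2j}}. \tag{2.2}$$

**Lemma 2.2.** *Suppose that $G_i^p\not\le G_{pi}$, or that $(\operatorname{ad}u)^p$ is an outer derivation of $L$ for some $u\in L_i$. Then $G_j^p\ge G_{j+(p-1)i+1}$ for all $j>i$, and $G$ is $p$-adic analytic.*

*Proof.* Let $e(j)=\sup\{e:G_j^p\le G_{j+e}\}$. Suppose that $g\in G_j$ and $g^p$ has weight $m<pj$. Choose $b\in G$ such that $[b,g^p]$ has weight $m+1$. By (2.2), $G_{j+1}^p\not\le G_{m+2}$. Thus
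$$e(j)<(p-1)j\quad\Longrightarrow\quad e(j+1)\le e(j).$$

If $G_i^p\le G_{pi}$ and $G_{i+1}^p\le G_{pi+2}$, then (2.2) shows that $(\operatorname{ad}u)^p$ agrees on $L_1$ with an inner derivation, for every $u\in L_i$. So either hypothesis gives $e(i+1)\le(p-1)i$. By induction, $e(j)\le(p-1)i$ for all $j>i$, and (2.1) gives the inclusion. For large $j$ the subgroup $G_j$ is therefore powerful, so $G$ is analytic [DDMS]. ∎

**Lemma 2.3.** *In cases (II) and (III), $(\operatorname{ad}u)^p$ is outer for some homogeneous $u$ of degree at most $p$.*

*Proof.* We use the identity $[a[bc^n]]=\sum_i(-1)^i\binom ni[ac^ibc^{n-i}]$.

In case (II), put $v_1=[yx^{p-2}]$ and $v_{k+1}=[v_kxyx^{p-3}]$. Then $v_k$ spans $L_{k(p-1)}$ for $k\le p$. For $k<p$ the identity gives
$$[v_kxv_1]=[v_{k+1}x],\qquad [v_kyv_1]=-[v_kyx^{p-2}y]=\begin{cases}2[v_2y]&k=1,\\ [v_{k+1}y]&k>1.\end{cases}$$
Hence $[xv_1^p]=[xv_p]\neq0$ and $[yv_1^p]=2[yv_p]\ne0$. So $(\operatorname{ad}v_1)^p$ is not a multiple of $\operatorname{ad}v_p$.

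In case (III), put $z=[yx^{p-1}]$. For $0\ne a\in L_j$ with $p<j\le p^2-p+1$, exactly one term of $[az]=\sum_i[ax^iyx^{p-1-i}]$ is nonzero. Since $[yz]\ne0$, we get $[yz^p]\ne0$. But $y$ centralizes $L_{p^2}$, so $(\operatorname{ad}z)^p$ is outer. ∎

**Corollary 2.4.** *If $G$ is not $p$-adic analytic, then (I) holds and $G_i^p\le G_{pi}$ for all $i$.* ∎

### 2.3. The algebras of case (I)

These are loop algebras [Car, Av] of the following two absolutely simple restricted Lie algebras.

* The Witt algebra $W$ has basis $e_{-1},\dots,e_{p-2}$, with $[e_i,e_j]=(j-i)e_{i+j}$ and $e_k=0$ outside this range.
* The Hamiltonian algebra $H$ has basis $X^iY^j$, where $0\le i,j<p$ and $(i,j)\ne(0,0),(p-1,p-1)$. Its bracket is $f_Xg_Y-f_Yg_X$, computed in $\mathbb F[X,Y]/(X^p,Y^p)$ modulo constants. It has dimension $p^2-2$.

We need an explicit model. Put $c_k=1+(k-1)\delta$. On $\mathcal P=(\mathbb F[\xi]/(\xi^p))[T^{\pm1}]$ define
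$$[fT^k,gT^l]=(c_kfg'-c_lf'g)T^{k+l},\qquad \deg \xi^iT^k=k(p-1)+1-i.$$
Let $\mathcal L$ be $[\mathcal P,\mathcal P]$ modulo the centre of $\mathcal P$. This removes the basis vectors $T^k$ with $c_k=0$ and $\xi^{p-1}T^{k+1}$ with $c_k=-1$.

Let $x$ be the derivation with $[u,x]=\partial u/\partial\xi$, and let $y=\xi^{p-1}T$. Then $y$ centralizes $\xi^iT^k$ for $i\ge2$. For $w=\xi T^k$ we have
$$[wxy]=-c_k\xi^{p-2}T^{k+1},\qquad [wyx]=(c_k+1)\xi^{p-2}T^{k+1}.$$
So $\mathbb Fx\oplus\mathbb Fy\oplus\bigoplus_{i\ge2}\mathcal L_i$ has pattern (I), and we identify it with $L$. It acts faithfully on $\mathcal L$.

Put $s=T$ if $\delta=0$, and $s=T^p$ otherwise. Let $A=\mathbb F[s^{\pm1}]$, and let $d$ be the degree of multiplication by $s$. The bracket of $\mathcal L$ and the action of $L$ are $A$-linear. By periodicity, the covering property holds for the action of $L_1$ in every degree of $\mathcal L$.

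If $\delta=0$, then $\mathcal L=W\otimes A$. If $\delta\ne0$, choose $m$ with $c_m=0$. The map $fT^k\mapsto fT^{k-m}$ turns the bracket into the Poisson bracket with $\{T,\xi\}=\delta T^{m+1}$. Put $X=T$ and $Y=\xi/(\delta T^{m+1})$. Then $\mathcal L$ has the same description over $A$ as $H$ has over $\mathbb F$, except that $X^p=s$. The vectors $s^kX^iY^j$ are homogeneous.

Write $S=W$ if $\delta=0$, and $S=H$ otherwise. Replacing $X$ by $X-s^{1/p}$ in the second case, we get
$$\mathcal L\otimes_AA^{1/p}\cong S\otimes A^{1/p}. \tag{2.3}$$
So $\mathcal L$ is perfect and centreless. By Burnside's theorem, $\operatorname{ad}\mathcal L$ generates the ring $\operatorname{End}_A\mathcal L$.

## 3. The analytic case

**Proposition 3.1.** *If $G$ is $p$-adic analytic, it is virtually abelian.*

*Proof.* Suppose not, and let $\mathfrak h$ be the $\mathbb Q_p$-Lie algebra of $G$. By (2.1), $\mathfrak h$ has no proper nonzero $G$-invariant ideal. So it is semisimple, and $G$ permutes its simple ideals transitively.

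If $\Lambda'\subseteq\Lambda$ are $G$-invariant lattices in $\mathfrak h$, then for large $n$ the module $\Lambda/\Lambda'$ is isomorphic to the normal section $\exp(p^n\Lambda)/\exp(p^n\Lambda')$. So (T1) and (T2) apply to invariant lattices.

We use the following standard facts from Bruhat–Tits theory [Ti, MP, RY]. The simply connected group of $\mathfrak h$ is a product of Weil restrictions of absolutely simple groups. These split over tame extensions, since $p>3$. Let $\Delta$ be the local Dynkin diagram over the maximal unramified extension $\mathbb Q_p^{\rm nr}$. Its components are isomorphic affine diagrams.

The compact group $G$ fixes a point of the building. The number of chambers containing that point is prime to $p$, so $G$ stabilizes a chamber. It therefore fixes the point of that chamber where all simple affine roots over $\mathbb Q_p^{\rm nr}$ take the same value. Let $(\mathfrak h_i)_{i\in\mathbb Z}$ be the Moy–Prasad lattices at this point, rescaled so that the common value is $1$. They are $G$-invariant.

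Put $U_i=\mathfrak h_i/\mathfrak h_{i+1}$. Over $\bar{\mathbb F}$, each of $U_1$ and $U_{-1}$ is a direct sum of root lines indexed by the nodes of $\Delta$, and $G$ permutes these lines. Since $G$ is pro-$p$, both are permutation modules. The dimension of $U_0$ is the number of nodes minus the number of components.

*Suppose the components are not of type $A_{n-1}^{(1)}$ with $p\mid n$.* Then they have no automorphism of order $p$. So each $G$-orbit of components contributes as many orbits of nodes as a component has nodes. By (T1), $\dim U_1^G\le2$. Hence the set $\Omega$ of components is a single orbit, each component has two nodes, and $U_1\otimes\bar{\mathbb F}\cong\bar{\mathbb F}[\Omega]^2$.

If $|\Omega|>1$, the first two socle layers of $U_1$ give diamonds in consecutive degrees. If $|\Omega|=1$, then $U_{-1},U_0,U_1$ are trivial modules of dimensions $2,1,2$, giving diamonds two degrees apart. Both contradict §2.1.

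*Suppose the components have type $A_{n-1}^{(1)}$ with $p\mid n$.* Over $\mathbb Q_p^{\rm nr}$ each factor is $\mathfrak{sl}_n$ over a valued field, with lattices $\mathfrak{sl}_n\cap\mathfrak P^i$. Here $\mathfrak P$ is the radical of the order of integral matrices that are upper triangular over the residue field. Consider the $G$-invariant lattice
$$\Lambda=\{a\in\mathfrak h:[a,\mathfrak h_i]\subseteq\mathfrak h_i\text{ for all }i\}.$$
Its formation commutes with unramified base change. After base change it contains $E_{11}-\frac1nI$, whose diagonal entries are not integral. So $\Lambda\not\subseteq\mathfrak h_{-1}$.

No nonzero element of $U_{-1}$ commutes with $U_0$, so $\Lambda\cap\mathfrak h_{-1}=\mathfrak h_0$. This has index at least $p^n$ in $\mathfrak h_{-1}$, contradicting (T2). ∎

**Proposition 3.2.** *If $G$ is virtually abelian, then it has dimension $p(p-1)$ and $L$ is $\mathcal Y_0$, $\mathcal Y_1$ or $\mathcal Y_\infty$. There are finitely many such groups.*

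*Proof.* The algebras of case (I) are insoluble, so (II) or (III) holds. For large $j$ we have $G_j\cong\mathbb Z_p^n$, and Lemmas 2.2 and 2.3 give
$$n=\log_p|G_j:G_j^p|\le2(p^2-p+1)<p^2(p-1).$$

Let $C$ be the centralizer of $G_j$. Its derived subgroup is finite by Schur's theorem, so (2.1) gives $C\cong\mathbb Z_p^n$. The nontrivial finite $p$-group $G/C$ acts faithfully and irreducibly on $C\otimes\mathbb Q_p$. Hence $n=p^a(p-1)$, and $G/C$ embeds in the iterated wreath product of $a+1$ copies of $C_p$ [LM, Ch. 10]. The bound above gives $a\le1$.

If $a=0$, then $C$ is an abelian maximal subgroup, and $y$ centralizes every $L_i$ with $i\ge2$. This is false for $i=p-1$. So $a=1$.

There are now finitely many choices for $G/C$. There are finitely many for the lattice $C$ by the Jordan–Zassenhaus theorem, and $H^2(G/C,C)$ is finite. So there are finitely many groups $G$.

Since $C_p\wr C_p$ has class $p$, the ideal $I=\bigoplus_{i>p}L_i$ is abelian. Hence $L_p$ acts on $I$ by $L$-endomorphisms. A nonzero homogeneous $L$-endomorphism of $I$ is injective, because nonzero graded ideals have finite codimension.

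In case (III), the element $z$ of Lemma 2.3 therefore gives an $L$-isomorphism $I\to\bigoplus_{i>2p}L_i$. The pattern has period $p$, so $L$ is $\mathcal Y_1$ or $\mathcal Y_0$.

In case (II), $L_p$ acts trivially on $I$, since $\dim L_{2p-1}>\dim L_{3p-1}$. So $v_1$ acts on $I$ as an $L$-endomorphism, which is nonzero by the proof of Lemma 2.3. The pattern has period $p-1$, so $L=\mathcal Y_\infty$. ∎

## 4. An adjoint representation

All filtrations on vector spaces are decreasing, exhaustive, complete and indexed by $\mathbb Z$. We write $v$ for the degree function of a filtration. For an operator $\tau$ put $v(\tau)=\inf_a(v(\tau a)-v(a))$. The induced homogeneous operator of this degree is the *leading part* of $\tau$.

**Theorem 4.1.** *Let $\mathcal L=\bigoplus_{i\in\mathbb Z}\mathcal L_i$ be a perfect centreless graded Lie algebra over $A=\mathbb F[s^{\pm1}]$, with finite components and $\deg s=d>0$. Let $G$ be a pro-$p$ group with $G_i^p\le G_{pi}$ for all $i$. Suppose that $L(G)$ is a graded subalgebra of $\operatorname{Der}_A\mathcal L$ and equals $\operatorname{ad}\mathcal L$ in all large degrees.*

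*Then $G$ acts by automorphisms on a filtered Lie $\mathbb F$-algebra $\mathfrak g$ with $\operatorname{gr}\mathfrak g=\mathcal L$, such that:*

1. *if $g$ has weight $i$, then $v(g-1)=i$ and $g-1$ has leading part $\bar g$;*
2. *$(\operatorname{ad}a)^p$ is inner for every $a\in\mathfrak g$.*

*Proof.* **Step 1: a limit of deep sections.** Fix a non-principal ultrafilter on $\mathbb N$. For $\alpha\in\mathbb Q_{>0}$ and $i\in\mathbb Z$, let $\Gamma_{\alpha,i}$ be the ultraproduct over $\nu$ of the groups $G_{\alpha\nu!+i}$. We have $[\Gamma_{\alpha,i},\Gamma_{\beta,j}]\le\Gamma_{\alpha+\beta,i+j}$, and $\Gamma_{\beta,j}\le\Gamma_{\alpha,i}$ whenever $\beta>\alpha$. Hence
$$V_\alpha=\bigcup_i\varprojlim_j\Gamma_{\alpha,i}/\Gamma_{\alpha,j}$$
is a filtered abelian group on which every $\Gamma_{\beta,j}$ acts trivially.

Commutators induce biadditive maps $B_{\alpha,\beta}:V_\alpha\times V_\beta\to V_{\alpha+\beta}$. By the Hall–Witt identity they make $V(G)=\bigoplus V_\alpha$ a Lie ring, on which $G$ acts by conjugation. This much holds for any group. The hypothesis on powers gives $pV_\alpha=0$.

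Division by $s^{\alpha\nu!/d}$ identifies $\operatorname{gr}V_\alpha$ with $\mathcal L$. Lift this to a linear identification of $V_\alpha$ with the completion $\hat{\mathcal L}$. Then $B_{\alpha,\beta}=\sum_{m\ge0}B^{(m)}_{\alpha,\beta}$, where $B^{(m)}_{\alpha,\beta}$ has degree $m$ and $B^{(0)}_{\alpha,\beta}$ is the bracket of $\mathcal L$.

**Step 2: making the bracket independent of $\alpha$ and $\beta$.** Suppose that the components of degree less than $m$ are independent of $\alpha,\beta$, where $m\ge1$.

Let $R$ be the non-unital ring spanned over $\mathbb F$ by monomials $u^\alpha$, $\alpha\in\mathbb Q_{>0}$. It has no zero divisors, and all its elements are $p$-th powers. Let $\varepsilon$ be evaluation at $u=1$, with kernel $I$.

Any finite subset of $I$ lies in $rI$ for some $0\ne r\in I$. Indeed, it lies in $(u^{2\gamma}-u^\gamma)\mathbb F[u^\gamma]$ for some $\gamma$, and we can take $r=(u^{2\gamma}-u^\gamma)^{1/p}$. In particular $I^2=I$, so the ideal $J=\mathcal L\otimes I$ of $\mathcal M=\mathcal L\otimes R$ is perfect.

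Define an antisymmetric bilinear map $c:\mathcal M\times\mathcal M\to\mathcal L$ by $c(au^\alpha,bu^\beta)=B^{(m)}_{\alpha,\beta}(a,b)$. In the degree $m$ part of the Jacobi identity, the terms not involving $c$ factor through $\varepsilon$ in each argument. So for $z\in\mathcal M$ and $a,b\in J$,
$$[\varepsilon z,c(a,b)]+c(z,[a,b])=c([z,a],b)+c(a,[z,b]). \tag{4.1}$$

*We claim that $c(ra,b)=c(a,rb)$ for $a,b\in J$ and $r\in R$.* Let $D_r(a,b)$ be the difference. Applying (4.1) to $(ra,b)$ and to $(a,rb)$ gives $D_r([z,a],b)=-D_r(a,[z,b])$ for $z\in J$. Hence, for $r'\in R$,
$$D_r(r'[z,a],b)=-D_r(a,[r'z,b])=D_r([z,a],r'b).$$
As $J$ is perfect, $D_r(r'a,b)=D_r(a,r'b)$ for all $a,b\in J$. Therefore
$$D_{r^p}(a,b)=\sum_{k=0}^{p-1}D_r(r^{p-1-k}a,r^kb)=p\,D_r(r^{p-1}a,b)=0.$$
Every element of $R$ is a $p$-th power, so the claim follows.

*We claim that $\sum[a_i,b_i]=0$ in $J$ implies $\sum c(a_i,b_i)=0$.* Write $a_i=ra_i'$ with $0\ne r\in I$ and $a_i'\in J$. Then $\sum[a_i',b_i]=0$. For $z\in\mathcal M$, the first claim and two uses of (4.1) give
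$$\Big[\varepsilon z,\sum c(a_i,b_i)\Big]=\sum\big(c([rz,a_i'],b_i)+c(a_i',[rz,b_i])\big)=c\Big(rz,\sum[a_i',b_i]\Big)=0.$$
Since $\mathcal L$ is centreless, this proves the second claim.

Thus $\lambda([a,b])=c(a,b)$ defines a linear map $\lambda:J\to\mathcal L$ of degree $m$. Extend it to a map of degree $m$ on $\mathcal M$. Change the identification of $\hat{\mathcal L}$ with $V_\alpha$ by $a\mapsto a+\lambda(au^\alpha)$. The lower components of the bracket are unchanged, and $c(z,w)$ becomes
$$c(z,w)+[\lambda z,\varepsilon w]+[\varepsilon z,\lambda w]-\lambda[z,w].$$
By (4.1), this vanishes for $w\in J$. So the degree $m$ component is now independent of $\alpha,\beta$.

These changes converge as $m\to\infty$. In the limit all the $B_{\alpha,\beta}$ equal a single Lie bracket on $\hat{\mathcal L}$, and this defines $\mathfrak g$.

**Step 3: the action.** An element $g\in G$ acts on $V_\alpha=\mathfrak g$ by a map $g_\alpha$ with $v(g_\alpha-1)\ge1$, and $g_{\alpha+\beta}[a,b]=[g_\alpha a,g_\beta b]$.

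Suppose that the components of $g_\alpha$ below degree $m$ are independent of $\alpha$. The degree $m$ components define a linear map $\lambda:\mathcal M\to\mathcal L$. The last equation shows that $\lambda$ vanishes on $[J,J]=J$. So the degree $m$ components are also independent of $\alpha$. By induction $g_\alpha$ is independent of $\alpha$, and it is an automorphism of $\mathfrak g$.

Property 1 holds by construction. For property 2, represent $a\in V_1$ by an element of some $\Gamma_{1,i}$. Its $p$-th power defines $a'\in V_p$. For $b\in V_1$, the error terms of (2.2) vanish in $V_{p+1}$. So $(\operatorname{ad}a)^p=\operatorname{ad}a'$ on $\mathfrak g$. ∎

## 5. Recovering a local field

In this section and the next, $G$ is not $p$-adic analytic. By Corollary 2.4 and §2.3, Theorem 4.1 applies. Our aim is to lift $s$ to the centroid of $\mathfrak g$.

**Lemma 5.1.** *Let $S$ be $W$ or $H$. Every $S$-module map $\beta:S\otimes S\to S$ is a multiple of the bracket.*

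*Proof.* For $W$, put $w=e_{p-2}$ and $u=e_{-1}$, and let $\mathfrak n$ be spanned by the $e_i$ with $i\ge1$. For $H$, put $w=X^{p-1}Y^{p-2}$ and $u=Y$, and let $\mathfrak n$ be spanned by $X^2$ and the monomials of degree at least $3$.

In both cases $\mathfrak n$ kills $w$, and $u$ generates $S$ as an $\mathfrak n$-module. (For $H$, the space $\mathbb FY+[\mathfrak n,Y]$ contains all monomials except the $X^{p-1}Y^j$ and $X^{p-2}Y^{p-1}$. These are reached by bracketing with $X^2$ and $Y^3$.) Since $w$ generates the module $S$, the map $\beta$ is determined by $\beta(w,u)$.

For $W$, this value lies in a one-dimensional eigenspace of $\operatorname{ad}e_0$. For $H$, it commutes with $XY$ and $Y^3$, so it is a multiple of $X^{p-2}Y^{p-2}$. ∎

**Lemma 5.2.** *Let $S$ be $W$ or $H$. Every extension $0\to S\to E\to S\to0$ of restricted $S$-modules splits.*

*Proof.* A linear splitting gives a cocycle $\sigma:S\to\operatorname{End}S$, satisfying
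$$\sigma([f,g])u=[f,\sigma(g)u]-\sigma(g)[f,u]-[g,\sigma(f)u]+\sigma(f)[g,u]. \tag{5.1}$$
We must show that $\sigma$ is a coboundary $f\mapsto[\operatorname{ad}f,\tau]$.

**The algebra $W$.** Lift $e_{p-2}$ to an eigenvector of $e_0$ and apply powers of $e_{-1}$. This gives a splitting with $\sigma(e_{-1})=\sigma(e_0)=0$. We may treat the homogeneous components of $\sigma$ separately, and their degrees are multiples of $p$.

Suppose that $\sigma\ne0$ is homogeneous, and let $l\ge1$ be minimal with $\sigma(e_l)\ne0$. Then $\sigma(e_l)$ commutes with $\operatorname{ad}e_{-1}$, so it is a multiple of a power of $\operatorname{ad}e_{-1}$. This forces $\deg\sigma=-p$.

Write $\sigma(e_i)e_{p-1-i}=m_ie_{-1}$, so that $m_l\ne0$ and $m_{p-1}=0$. For $i,j\ge1$ with $i+j\le p-1$, equation (5.1) with $u=e_{p-1-i-j}$ reads
$$(j-i)m_{i+j}=(2i+j+1)m_j-(i+2j+1)m_i.$$
Taking $i=1$ gives $m_3=5m_2-6m_1$, then $m_4=15m_2-22m_1$, then $3m_5=105m_2-164m_1$. Taking $(i,j)=(2,3)$ gives $m_5=31m_2-48m_1$. Hence $3m_2=5m_1$, and the recurrence with $i=1$ yields $3m_j=(2j+1)m_1$ for all $j\le p-1$. Now $m_{p-1}=0$ forces every $m_j$ to vanish, a contradiction.

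**The algebra $H$.** Give $X^iY^j$ the *weight* $i-j\in\mathbb F$. The weight spaces are the eigenspaces of the toral element $XY$, so $E$ is also graded by weight. The elements $X$ and $Y$ act as $\partial_Y$ and $-\partial_X$. They make $H$ and $E$ into modules over the self-injective algebra $D=\mathbb F[\partial_X,\partial_Y]/(\partial_X^p,\partial_Y^p)$.

The truncated polynomial ring is free over $D$ on $\Omega=X^{p-1}Y^{p-1}$. So $H$ has generators $w_1=\partial_X\Omega$ and $w_2=\partial_Y\Omega$, with defining relations
$$\partial_Yw_1=\partial_Xw_2,\quad \partial_X^{p-1}w_1=0,\quad\partial_Y^{p-1}w_2=0,\quad\partial_X^{p-2}\partial_Y^{p-1}w_1=0. \tag{5.2}$$

Lift $w_1,w_2$ to weight vectors of $E$. The errors in (5.2) lie in the weight zero space of $H$. That space is contained in the image of $\partial_Y$, so we can correct the first relation by changing the lift of $w_1$. Each remaining error is killed by $\partial_X$ or $\partial_Y$. Both are injective on the weight zero space, so these errors vanish. Thus we may assume $\sigma(X)=\sigma(Y)=\sigma(XY)=0$.

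We may also assume that $\sigma$ has a single bidegree $\nu$, meaning
$$\sigma(X^aY^b)(X^cY^e)\in\mathbb F\,X^{a+c-1+\nu_1}Y^{b+e-1+\nu_2}.$$
Then $\nu_1\equiv\nu_2\pmod p$. By the symmetry $(X,Y)\mapsto(Y,-X)$, assume $\nu_1\ge\nu_2$.

Suppose that $f$ is a monomial of weight $\pm2$ or $3$ with $\sigma(f_X)=\sigma(f_Y)=0$. Then $\sigma(f)$ is $D$-linear. Constants have weight zero, so the images of $w_1,w_2$ satisfy the first three relations (5.2) in the truncated polynomial ring itself. By self-injectivity, $\sigma(f)$ is a scalar multiple of some $\partial_X^i\partial_Y^j$.

Such a monomial is nonzero on $H$ exactly when $i,j<p$ and $i+j\le2p-4$. Moreover
$$[\operatorname{ad}X^2,\partial_X^i\partial_Y^j]=-2i\,\partial_X^{i-1}\partial_Y^{j+1}. \tag{5.3}$$
We now remove the values of $\sigma$ at $X^2$, $Y^2$ and $X^3$ in turn.

*The value at $X^2$.* Since $\nu_1\ge\nu_2$, it is a multiple of some $\partial_X^i\partial_Y^{i+2}$. By (5.3), it is removed by a multiple of the coboundary of $(\partial_X\partial_Y)^{i+1}$.

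*The value at $Y^2$.* It now commutes with $\operatorname{ad}X^2$, so it is a multiple of $\partial_Y^{p-2}$ or of $\partial_X\partial_Y^{p-1}$.

* In the first case $\nu=(1,1-p)$. Let $\tau$ send $X^iY^{p-1}$ to $X^{i+1}/(i+1)$ and kill the other monomials. It commutes with the actions of $X,Y,XY,X^2$, while $[\operatorname{ad}Y^2,\tau]Y^{p-1}=-2Y$. So a multiple of its coboundary removes $\sigma(Y^2)$.
* In the second case $\nu=(0,-p)$, so $\sigma(f)Y=0$ for all $f$. Equation (5.1) with $g=Y^2$ and $u=Y$ gives $\sigma(Y^2)\partial_X=0$. Hence $\sigma(Y^2)=0$.

*The value at $X^3$.* Now $\sigma$ is equivariant for $\mathfrak{sl}_2=\langle X^2,XY,Y^2\rangle$. For $1\le k\le2p-3$, the span $H_k$ of the monomials of degree $k$ is a simple $\mathfrak{sl}_2$-module. By (5.3), $\sigma(X^3)$ is a multiple of $\partial_X^{p-4}\partial_Y^{p-1}$ or of $\partial_Y^3$.

* In the first case $\nu=(2-p,2-p)$. Let $\tau$ be an $\mathfrak{sl}_2$-isomorphism $H_{2p-3}\to H_1$, extended by zero. Its coboundary vanishes on $H_1+H_2$, while $[\operatorname{ad}X^3,\tau]X^{p-3}Y^{p-1}\neq0$. So a multiple of it removes $\sigma(X^3)$.
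* In the second case $\nu=(-2,-2)$. The map $H_6\to\operatorname{End}H_1$ induced by $\sigma$ is zero, since $H_6$ is simple of dimension $7$. Also $\sigma(Y^5)X=\sigma(X^3)X=0$ by bidegree. Equation (5.1) with $(f,g,u)=(Y^5,X^3,X)$ gives $\sigma(X^3)Y^4=0$. Hence $\sigma(X^3)=0$.

The subalgebra $\ker\sigma$ now contains $H_1+H_2+H_3$. Since $[X^3,H_k]\ne0$ for $k\le2p-4$, it is all of $H$. ∎

**Lemma 5.3.** *Let $E$ be an extension of the adjoint module of the Lie $\mathbb F$-algebra $S\otimes A$ by itself. If $E$ is restricted as a module for $S\otimes1$, then it splits.*

*Proof.* By Lemma 5.2, $E\cong S\otimes U$ as an $S$-module, for some vector space $U$. By Lemma 5.1, $a\otimes f$ acts as $\operatorname{ad}a\otimes\rho(f)$ for some linear map $\rho:A\to\operatorname{End}U$. The module axiom reads
$$\operatorname{ad}a\operatorname{ad}b\otimes\big(\rho(f)\rho(g)-\rho(fg)\big)=\operatorname{ad}b\operatorname{ad}a\otimes\big(\rho(g)\rho(f)-\rho(fg)\big).$$
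For $(a,b)=(e_0,e_{-1})$ or $(XY,X)$, the operators $\operatorname{ad}a\operatorname{ad}b$ and $\operatorname{ad}b\operatorname{ad}a$ are linearly independent. So $\rho$ is multiplicative. Thus $U$ is an $A$-module extension of $A$ by $A$, and it splits. ∎

**Proposition 5.4.** *There is an operator $\theta$ on $\mathfrak g$ which commutes with $\operatorname{ad}\mathfrak g$ and has leading part $s$.*

*Proof.* If $\delta\neq0$, we first change the filtration of $\mathfrak g=\hat{\mathcal L}$. Give a basis vector $s^kX^iY^j$ of degree $n$ the new degree $2pn-(i-1)$. In a bracket of basis vectors, the terms obtained by using $X^p=s$ now have excess degree at least $p$. So do all terms that were already of higher order. Thus the new graded algebra is $H\otimes A$.

In both cases we now have a filtration with graded algebra $S\otimes A$. Write $d'$ for the degree of $s$ in it.

Let $\theta$ have leading part $s$, and suppose that $v([\theta,\operatorname{ad}a])\ge d'+v(a)+m$ for all $a$. This holds at the start with $m=1$. The components of exactly this degree define a linear map $\sigma:S\otimes A\to\operatorname{End}_{\mathbb F}(S\otimes A)$. It is a cocycle, because commutation with $\theta$ is a derivation.

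Let $a\in S$ be homogeneous, with lift $\tilde a$. By Theorem 4.1, $(\operatorname{ad}\tilde a)^p=\operatorname{ad}b$ for some $b$. Since $S\otimes A$ is centreless, $v(b)\ge p\deg a$, and the component of $b$ in that degree is $a^{[p]}$. Commuting with $\theta$ gives
$$\sigma(a^{[p]})=\sum_{i=0}^{p-1}(\operatorname{ad}a)^i\sigma(a)(\operatorname{ad}a)^{p-1-i}.$$
So the extension defined by $\sigma$ is restricted over $S$.

By Lemma 5.3, $\sigma(a)=[\tau,\operatorname{ad}a]$ for some $\tau$, which we may take homogeneous of degree $d'+m$. Replacing $\theta$ by $\theta-\tau$ increases $m$. In the limit, $\theta$ commutes with $\operatorname{ad}\mathfrak g$.

If $\delta\ne0$, we return to the old filtration. The operator $\theta$ raises new degrees by at least $2pd$, and exponents of $X$ differ by less than $p$. So it raises old degrees by at least $d$. Its component of old degree $d$ commutes with the ring generated by $\operatorname{ad}\mathcal L$, which is $\operatorname{End}_A\mathcal L$. That component is therefore a multiple of $s$, and the new leading part shows that it equals $s$. ∎

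So $\mathfrak g$ is a Lie algebra of dimension $\dim S$ over the local field $K=\mathbb F((\theta))$. Passing to graded objects, and using that $\operatorname{ad}\mathcal L$ generates $\operatorname{End}_A\mathcal L$, we obtain:

* **(B1)** A $K$-subalgebra of $\operatorname{End}_K\mathfrak g$ whose leading parts include $\operatorname{ad}\mathcal L_i$ for all large $i$ is the whole of $\operatorname{End}_K\mathfrak g$.
* **(B2)** $\mathfrak g$ has no proper nonzero $G$-invariant $K$-subspace.

By (B1), $\bar{\mathfrak g}=\mathfrak g\otimes_K\bar K$ is simple and $K$ is the centroid of $\mathfrak g$. So $G$ acts on $K$ by $\varphi_g(\lambda)=g\lambda g^{-1}$, and it acts semilinearly on $\mathfrak g$. For $g\in G_m$ we have $v(\varphi_g(\theta)-\theta)\ge d+m$. Thus $\varphi$ is a continuous homomorphism from $G$ to the Nottingham group of $K$.

## 6. Proof of Theorem A

The classical simple Lie algebras in characteristic $p\ge7$ have the following dimensions: $n^2-1$ with $p\nmid n$; $n^2-2$ with $p\mid n$, for $\mathfrak{psl}_n$; triangular numbers, in types $B,C,D$; and $14,52,78,133,248$. None of these equals $p$. Since $p^2-2\equiv2\pmod3$ is not triangular, the only classical algebra of dimension $p^2-2$ is $\mathfrak{psl}_p$.

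**Proposition 6.1.** *If $\delta=0$, then $G\cong\mathcal N$.*

*Proof.* The simple algebra $\bar{\mathfrak g}$ has dimension $p$. By the classification of simple modular Lie algebras [Str], it is the Witt algebra.

By [Wa], the functor $B\mapsto\operatorname{Der}_KB$ is an equivalence from $K$-forms of $K[\xi]/(\xi^p)$ to $K$-forms of the Witt algebra, with isomorphisms as morphisms. So $\mathfrak g=\operatorname{Der}_KB$. A semilinear automorphism is an isomorphism from a twist of $\mathfrak g$ to $\mathfrak g$. Hence the action of $G$ comes from a unique $\varphi$-semilinear action on $B$.

The ring $B$ is local, and $\mathfrak g$ is a free $B$-module of rank one. If the maximal ideal $\mathfrak m$ of $B$ were nonzero, then $\mathfrak m\mathfrak g$ would contradict (B2). So $B$ is a purely inseparable field extension of degree $p$, namely $B=\mathbb F((t))$ with $t^p=\theta$.

The Frobenius map identifies the action of $G$ on $B$ with $\varphi$. This action is faithful, because the action on $\mathfrak g$ is. So $G$ is a closed subgroup of $\mathcal N$, acting naturally on $\mathfrak g=B\frac{d}{dt}$.

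Let $F^i$ denote the filtration of $\mathfrak g$. As in (2.1), if $\Lambda$ is a $G$-invariant lattice and $i$ is maximal with $\Lambda\subseteq F^i$, then $[\Lambda,G]=F^{i+1}$. Apply this to the lattices $\Lambda_j=t^{j+1}\mathbb F[[t]]\frac d{dt}$.

The group $\mathcal N$ acts trivially on $\Lambda_1/\Lambda_3$, which has order $p^2$. Hence $\Lambda_1=F^i$ and $\Lambda_3=F^{i+1}$ for some $i$. Since $\Lambda_0\not\subseteq F^i$, we get $[\Lambda_0,G]\supseteq\Lambda_1$. So the homomorphism
$$\mathcal N\to\Lambda_1/\Lambda_3,\qquad g\mapsto(g-1)\big(t\tfrac d{dt}\big),$$
is surjective on $G$. As $\mathcal N$ is two-generated, the kernel is its Frattini subgroup. Therefore $G=\mathcal N$. ∎

**Proposition 6.2.** *The case $\delta\ne0$ does not occur.*

*Proof.* Here $S=H$ and $\dim_K\mathfrak g=p^2-2$.

**Step 1: the action on $K$ is very close to trivial.** Let $f(m)\in[1,\infty]$ be maximal with $\varphi(G_m)\le\mathcal N_{f(m)}$. We claim that $f(m)/m\to\infty$. Consider the Lie polynomial and the group word
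$$\Sigma=\sum_{\pi\in S_4}\operatorname{sgn}(\pi)[a_0,a_{\pi1},\dots,a_{\pi4}],\qquad w=\prod_{\pi\in S_4}[g_0,g_{\pi1},\dots,g_{\pi4}]^{\operatorname{sgn}\pi}.$$

The polynomial $\Sigma$ vanishes on $K\frac d{d\theta}$. Indeed, it involves four differentiations in total, while a nonzero expression alternating in four functions needs at least $0+1+2+3$.

An element of $\mathcal N_n$ acts on $K$ as $1+D+D'$, where the derivation $D$ raises $\theta$-adic order by at least $n$ and $D'$ raises it by at least $2n$. Expanding commutators shows that the values of $w$ on $\mathcal N_n$ lie in $\mathcal N_{6n}$.

On $H$, the alternating sum of the products of $\operatorname{ad}X,\operatorname{ad}Y,\operatorname{ad}X^2,\operatorname{ad}Y^2$ is $8\partial_X\partial_Y\ne0$. By (2.3) and periodicity, $\Sigma$ takes a nonzero value on homogeneous elements of $\mathcal L$ with degrees in $[m,m+d)$. So for $m\ge2$, some value of $w$ on $G_m$ has weight less than $5m+5d$.

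By (2.1), the normal closure of that value contains $G_{5m+5d}$. Hence $f(5m+5d)\ge6f(m)$. Since $f$ is non-decreasing, the claim follows.

**Step 2: linearization.** Fix a $K$-basis of $\mathfrak g$. For $g\in G_m$, the $K$-linear map agreeing with $g$ on this basis differs from $g$ by an operator of degree at least $df(m)-O(1)$. So its matrix satisfies the polynomial equations for an endomorphism of $\mathfrak g$ to that precision.

Greenberg's theorem [Gr] says that, for a fixed polynomial system over $\mathbb F[[\theta]]$, an integral solution to sufficiently large precision $n$ agrees with an exact solution to precision $n/C-C'$. Here $C,C'$ are constants. Consequently, for $g$ of large weight we can choose $\rho(g)\in\operatorname{Aut}_K\mathfrak g$ such that
$$\frac1m\inf_{g\in G_m}v\big(g-\rho(g)\big)\longrightarrow\infty. \tag{6.1}$$
For such $g$, the leading part of $\rho(g)-1$ is $\bar g$. By (B1), $\operatorname{Aut}\bar{\mathfrak g}$ acts irreducibly on $\bar{\mathfrak g}$.

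The elements $c\in\bar{\mathfrak g}$ with $(\operatorname{ad}c)^2=0$ are closed under brackets. By Jacobson's form of Engel's theorem, they span a nilpotent subalgebra. This is a proper invariant subspace, so it is zero. Premet's theorem [Pr] says that a finite-dimensional simple Lie algebra over an algebraically closed field of characteristic $p>5$ with no such nonzero element is classical. Hence $\bar{\mathfrak g}\cong\mathfrak{psl}_p(\bar K)$.

**Step 3: lifting to $\mathrm{SL}_p$.** Extend $v$ to $\bar K$, and coordinatewise to vectors and matrices. Write $a\equiv_nb$ if $v(a-b)\ge n-O(1)$, with a constant independent of $n$ and of the group elements involved. All indices below are large.

The identity component of $\operatorname{Aut}\bar{\mathfrak g}$ is $\mathrm{PGL}_p(\bar K)$ [Ste]. The map $\mathrm{PGL}_p\to\mathrm{GL}(\bar{\mathfrak g})$ is a closed immersion, since it is injective on points and on Lie algebras. So an automorphism $\equiv_n1$ is conjugation by a matrix $\equiv_n1$. Dividing by the $p$-th root of the determinant gives its unique lift to $\mathrm{SL}_p(\bar K)$, and this lift is $\equiv_{n/p}1$.

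Let $\tilde\rho(g)$ be the lift of $\rho(g)$. By (6.1), $\tilde\rho$ is a continuous homomorphism on $G_m$ modulo the congruence subgroup of level $4m$. We claim that
$$\tilde\rho(g)\equiv_n1\quad\text{for }g\in G_n. \tag{6.2}$$

Put $m=\lfloor n/2\rfloor-d$. By periodicity, $[G_m,G_m]$ contains an element of weight less than $2m+2d$, so it contains $G_n$. Each matrix in $\tilde\rho(G_m)$ is a scalar times a matrix $\equiv_m1$. Commutators of such matrices are $\equiv_{2m}1$, and (6.2) follows.

Since $\det\tilde\rho(g)=1$, (6.2) shows that $\tilde\rho(g)\equiv_{2n}1+Z(g)$ for some $Z(g)\in\mathfrak{sl}_p(\bar K)$ with $Z(g)\equiv_n0$. Then $\rho(g)\equiv_{2n}1+\operatorname{ad}Z(g)$.

Apply a fixed $K$-linear left inverse of $\operatorname{ad}:\mathfrak g\to\operatorname{End}_K\mathfrak g$ to $\rho(g)-1$. This gives $a(g)\in\mathfrak g$ which agrees with the image of $Z(g)$ in $\bar{\mathfrak g}$ up to $\equiv_{2n}$. Therefore
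$$g\equiv_{2n}1+\operatorname{ad}a(g)\qquad(g\in G_n).$$
To this precision $a$ is additive on $G_n$, and $a(g)$ has leading term $\bar g$. By successive approximation, every element of $\mathfrak g$ of degree at least $n$ is $\equiv_{2n}a(g)$ for some $g\in G_n$.

**Step 4: the centre of $\mathfrak{sl}_p$.** The bracket of $\mathfrak{sl}_p(\bar K)$ factors through $\bar{\mathfrak g}\times\bar{\mathfrak g}$, so it gives a $K$-linear map $\bigwedge_K^2\mathfrak g\to\mathfrak{sl}_p(\bar K)$. Since $\mathfrak{sl}_p$ is perfect, the image has $K$-dimension at least $p^2-1>\dim\mathfrak g$. Hence there is an element $\sum a_i\wedge b_i$ with $\sum[a_i,b_i]=0$ in $\mathfrak g$ whose image is a nonzero scalar matrix $\lambda I$. After scaling, assume $v(a_i),v(b_i)\ge0$.

Let $n=kd$. Choose $g_i,h_i\in G_n$ with $a(g_i)\equiv_{2n}\theta^ka_i$ and $a(h_i)\equiv_{2n}\theta^kb_i$, and put $g=\prod[g_i,h_i]$. As an operator on $\mathfrak g$,
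$$g\equiv_{3n}1+\theta^{2k}\operatorname{ad}\sum[a_i,b_i]=1.$$
So $g$ has weight at least $3n-O(1)$, and (6.2) gives $\tilde\rho(g)\equiv_{3n}1$. On the other hand,
$$\tilde\rho(g)\equiv_{3n}\prod[\tilde\rho(g_i),\tilde\rho(h_i)]\equiv_{3n}1+\sum[Z(g_i),Z(h_i)]\equiv_{3n}1+\theta^{2k}\lambda I.$$
Since $v(\theta^{2k}\lambda)=2n+v(\lambda)$, this is a contradiction for large $n$. ∎

Propositions 3.1, 3.2, 6.1 and 6.2 prove Theorem A. Its last assertion holds because $L(\mathcal N)$ is insoluble. ∎

## 7. Proof of Theorem B

By Theorem A and Proposition 3.2, it remains to realize $\mathcal Y_1$, $\mathcal Y_0$ and $\mathcal Y_\infty$. Take respectively
$$(m,n)=(p-1,p-2),\quad(p-1,p-3),\quad(p-2,p-1).$$

Let $\zeta$ be a primitive $p$-th root of unity and $\pi=\zeta-1$. Let $[j]\in\mathbb Z_p$ be the Teichmüller lift of $j\in\mathbb F$, and let $Q$ be the group of functions $\mathbb F\to\mathbb Z_p[\zeta]$. Define affine maps of $Q$ by
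$$(xq)(j)=q(j+1),\qquad(yq)(j)=\zeta^{j^m}q(j)+[j]^n.$$
Let $G$ be the closed group they generate. Its linear part $P$ is generated by $x$ and the multipliers $\zeta^f$, where $f$ is a polynomial of degree at most $m$. So $|P|=p^{m+2}$, and $G$ is virtually abelian.

Filter $Q$ by subgroups $Q_w$, giving $\pi^k[j]^i$ the degree $k(m+1)+n+1-i$ for $0\le i<p$. Then $\operatorname{gr}Q=\mathbb F[\xi,\pi]/(\xi^p)$. The leading part of $x-1$ is $\partial_\xi$, and that of $\zeta^{j^i}-1$ is multiplication by $\pi\xi^i$. Filtering $P$ by operator degree gives a central filtration of $Q_1\rtimes P$, and hence of $G$.

Let $\mathfrak k\subseteq\operatorname{gr}G$ be generated by $\bar x=\partial_\xi$ and $\bar y$. The latter is the sum of the translation $\xi^n$ and the multiplier $\pi\xi^m$. With $y_k=(\operatorname{ad}\bar x)^k\bar y$, the bracket $[y_k,\bar y]$ is the translation
$$k!\left(\tbinom mk-\tbinom nk\right)\pi\xi^{m+n-k}.$$
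It is nonzero for $k=p-2$ and $k=p-1$.

The space $\operatorname{gr}_pQ$ is spanned by $[y_{p-2},\bar y]$, together with $y_{p-1}$ when $m=p-2$. In degrees at least $p$, the operators $\partial_\xi$ and $\pi\xi^m$ on $\operatorname{gr}Q$ have the covering property, with the pattern of $\mathcal Y_1$, $\mathcal Y_0$ or $\mathcal Y_\infty$ respectively. So $\mathfrak k$ contains $\operatorname{gr}Q_p$. It also maps onto $\operatorname{gr}P$.

Next we show that $G\cap Q\le Q_p$. This subgroup is normally generated by the values of the defining relators of $P$. Besides $x^p=1$, these are the following.

* The power $y^p$ lies in $pQ\le Q_p$.
* The commutators of $y$ with its conjugates under $\langle x\rangle$ are congruent to $\pm\pi\big(j^m(j+i)^n-(j+i)^mj^n\big)$ modulo $\pi^2$. In the first and third cases $\pi Q\le Q_p$. In the second, $Q_p$ consists of the $\pi q$ with $\sum_jq(j)\equiv0\pmod\pi$. This sum vanishes by the substitution $j\mapsto-j-i$, since $m$ and $n$ are even.
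* If $m=p-2$, there is also the product of the $p$ conjugates of $y$. It is constant modulo $\pi$, so it lies in $Q_p$.

Thus $|G:G\cap Q_w|\le|P|\,|Q_p:Q_w|$ for $w>p$. Comparing orders gives $\operatorname{gr}G=\mathfrak k$, and shows that $\mathfrak k_i=\mathbb Fy_{i-1}$ for $1<i<p$.

The component $\mathfrak k_p$ has basis $y_{p-1},[y_{p-2},\bar y]$. Of these, $\bar x$ kills only the first and $\bar y$ kills only the second. So $\mathfrak k$ is thin, with the required pattern. As it is generated in degree one, the filtration is the lower central series, and $L(G)=\mathfrak k$. ∎

## 8. Proof of Theorem C

Put $K=\mathbb F((t))$. The next lemma is a finite-level form of the field-of-norms method for embedding groups in $\mathcal N$; compare [Cam, Fe].

**Lemma 8.1.** *Let $Q$ be a finite $p$-group, $Z$ a central subgroup of order $p$, and $Q/Z\hookrightarrow\mathcal N$ an embedding. For every $M$, there is an embedding $Q\hookrightarrow\mathcal N$ congruent to the given homomorphism modulo $\mathcal N_M$.*

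*Proof.* Let $F$ be the fixed field of $Q/Z$ in $K$. Since $H^2(\operatorname{Gal}_F,\mathbb F)=0$, the surjection $\operatorname{Gal}_F\to Q/Z$ lifts to $Q$. A lift can be multiplied by any of the infinitely many characters $\operatorname{Gal}_F\to Z$. So the lifts restrict to infinitely many characters of $\operatorname{Gal}_K$. Only finitely many characters of order $p$ have conductor below a given bound.

Hence there is a Galois extension $K'/F$ with group $Q$ such that $K'/K$ is totally ramified, with ramification break $b\ge pM$.

The norm of a uniformizer $t'$ of $K'$ is a uniformizer of $K$ congruent to $t'^p$ modulo $t'^{\,p+b}$. Write $t$ as a power series in this norm, and apply the same series to $t'$. We may then assume $t\equiv t'^p\pmod{t'^{\,p+b}}$. If $q\in Q$ and $q(t')=u(t')$, then
$$q(t)\equiv u(t')^p=u(t'^p)\equiv u(t)\pmod{t'^{\,p+b}}.$$
So the action of $Q$ on $K'=\mathbb F((t'))$ is the required embedding. ∎

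We use the standard matrix descriptions of the groups $P$ in Theorem C, with the antidiagonal Hermitian form in case 2. The lower central series is $P_i=P\cap(1+\mathfrak P^i)$, where $\mathfrak P$ is the radical of the Iwahori order in cases 1 and 2, and of $M_n(\mathbb F[[t]])$ in case 3.

Let $\mathfrak g$ be the corresponding absolutely simple Lie algebra over $K$, filtered by the powers of $\mathfrak P$, and let $d$ be the degree of $t$. Then $L(P)$ is the positive part of the loop algebra $\mathcal L=\operatorname{gr}\mathfrak g$. In cases 1 and 2 it is the thin algebra of type $A_1^{(1)}$ or $A_2^{(2)}$, with second diamond in degree $3$ or $5$ [CMNS, Ma].

The group $\mathcal N$ acts on matrix entries. In case 2 we extend its action by requiring $\sigma(\sqrt t)/\sqrt t\in1+t\mathbb F[[t]]$. In all cases $[P_i,\mathcal N_n]\le P_{i+n}$.

**Construction.** We construct $G$ as the graph of a map $\varphi:P\to\mathcal N$ inside $P\rtimes\mathcal N$. Refine $(P_i)$ to a series $P=R_0>R_1>\cdots$ with factors of order $p$. Each $R_j$ is normal in $P\rtimes\mathcal N$.

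We define maps $\varphi_j:P\to\mathcal N$, inducing injections on $P/R_j$, whose graphs $G^{(j)}$ are subgroups. Start with $\varphi_0=1$. Given $\varphi_j$, apply Lemma 8.1 to $Q=G^{(j)}/R_{j+1}$ and $Z=R_j/R_{j+1}$, with some $M_j>2j+2$. Let $\psi$ be the resulting embedding, and put
$$\varphi_{j+1}(a)=\psi\big((a,\varphi_j(a))R_{j+1}\big).$$
The elements $\varphi_{j+1}(a)$ and $\varphi_j(a)$ act identically on $P/R_{j+1}$, and $\psi$ is a homomorphism. So the graph of $\varphi_{j+1}$ is again a subgroup.

Let $d_j\ge M_j$ be the depth of the nontrivial elements of $\psi(Z)$, and require $M_{j+1}>d_j$. Then the $\varphi_j$ converge uniformly to a map $\varphi$ whose graph is a closed subgroup $G$. For $a\in R_j\setminus R_{j+1}$, the depth of $\varphi(a)$ is exactly $d_j$. This is more than twice the weight of $a$.

Filter $G$ by its intersections with $P_i\rtimes\mathcal N_i$. Its graded algebra is $L(P)$, which is generated in degree one. So this filtration is the lower central series, and $L(G)\cong L(P)$.

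**Normal subgroups of open subgroups.** Fix $m\ge1$. The ring generated by the $\operatorname{ad}\mathcal L_i$ with $i\ge m$ is a graded $\mathbb F[t]$-module which spans $\operatorname{End}_{\mathbb F[t^{\pm1}]}\mathcal L$ over $\mathbb F[t^{\pm1}]$. So it contains all homogeneous endomorphisms of degree at least some $c=c(m)$. It follows that:

> $(*)$ A closed subgroup normalized by $G_m$ and containing an element of weight $i$ contains $G_{i+c}$.

In particular, $G$ is hereditarily just infinite.

**A commensurability invariant.** Consider the Lie ring $V(G)=\bigoplus V_\alpha$ from Step 1 of Theorem 4.1. The depth of $\varphi(a)$ exceeds twice the weight of $a$, so $(a,\varphi(a))\mapsto a$ identifies $V(G)$ with $V(P)$.

Send a sequence $(a_\nu)$ to the ultralimit of $t^{-\alpha\nu!/d}(a_\nu-1)$. This identifies each $V_\alpha$ with $\mathfrak g$, compatibly with brackets. For $\sigma\in\mathcal N$ we have $(\sigma(t)/t)^{\alpha\nu!/d}\to1$. So $(a,\sigma)\in G$ acts on each $V_\alpha$ as $\operatorname{Ad}(a)\circ\sigma$.

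Let $(\eta_\alpha)$ be an additive endomorphism of $V(G)$ that preserves each $V_\alpha$ and commutes with $\operatorname{ad}V(G)$. Then $[\eta_\alpha a,b]=[a,\eta_\beta b]$ for all $\alpha,\beta$. So $\eta_\alpha$ is independent of $\alpha$ and lies in the centroid $K$ of $\mathfrak g$. The ring of such endomorphisms is therefore $K$, and $G$ acts on it through $\varphi$.

Now let $G'$ be a second group obtained by this construction, with depths $d_j'$. Let $\iota$ be an isomorphism between open subgroups of $G$ and $G'$. By $(*)$, for large $i$ we have $G'_{k+c}\le\iota(G_i)\le G'_k$ for some $k$. Comparing indices shows that $|k-i|$ is bounded. So $\iota$ induces an equivariant isomorphism $V(G)\cong V(G')$ preserving each summand.

It follows that the two actions on $K$ are conjugate by a field automorphism. Every automorphism of $K$ preserves the valuation, and hence preserves depths. So the sets $\{d_j\}$ and $\{d_j'\}$ differ in only finitely many elements.

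Finally, carry out each step of the construction in two ways, producing a binary tree of choices. At each node, choose $M_j$ larger than every depth used so far in the tree. Distinct branches then give infinite sets of depths with finite intersection. The resulting $2^{\aleph_0}$ groups are pairwise non-commensurable. ∎
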